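\documentclass[11pt]{article}

\usepackage{geometry}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}

\def\Ex{{\mathbb E}}
\def\Prob{{\mathbb P}}
\def\er{{\mathbb R}}
\def\zet{{\mathbb Z}}
\def\ve{\varepsilon}
\def\bfu{\mathbf{u}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\title{Norms of Randomized Circulant Matrices via Spanning Trees}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We give a short elementary proof of the Latała--Świątkowski two-sided bound for the operator norm of a randomized circulant matrix, and we remove the $\log\log n$ factors from it. The upper estimate is obtained by enlarging the coefficients along a spanning tree of each walk in the trace expansion. It does not use the circulant structure, and it also leads to the dimension-free bounds that Latała and Świątkowski conjectured for general matrices.
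\end{abstract}

\section{Introduction and main results}

A basic problem in the nonasymptotic theory of random matrices is to find, up to universal constants, the mean operator norm of a matrix whose entries are independent but not identically distributed. For centered Gaussian entries the answer was given by Latała, van Handel and Youssef \cite{HLY}, who built on a bound of Bandeira and van Handel \cite{BvH}. This note deals mainly with Rademacher matrices $X=(a_{ij}\ve_{ij})_{i,j\leq n}$, where $A=(a_{ij})$ is a real deterministic matrix and $\ve_{ij}$ are independent uniform signs.

Let us fix the notation. The symbol $\|\cdot\|$ stands for the operator norm, $\|x\|_2$ for the Euclidean length of a vector, and $\|S\|_p=(\Ex|S|^p)^{1/p}$ for a random variable $S$. We write $f\lesssim g$ if $f\leq Cg$ with a universal constant $C$, and $f\sim g$ if $f\lesssim g\lesssim f$. The two parameters of interest are the largest Euclidean length of a row or a column of $A$, denoted by $\sigma(A)$, and
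\[
\|A\|_{\ve,p}:=\sup_{\|s\|_2,\|t\|_2\leq 1}\Big\|\sum_{i,j}a_{ij}\ve_{ij}s_it_j\Big\|_p .
\]

Latała and Świątkowski \cite[Theorem 1.3]{LS} proved that every circulant matrix $A$ satisfies
\begin{align}
\notag
\sigma(A)+\|A\|_{\ve,\log(n+1)}&\lesssim \Ex\|X\|
\\
\label{eq:LS}
&\lesssim \sqrt{\log\log(n+3)}\,\sigma(A)+\log\log(n+3)\,\|A\|_{\ve,\log(n+1)},
\end{align}
and that the iterated logarithms are not needed if $a_{ij}\in\{0,1\}$. For the upper estimate they split $A$ according to the size of its entries and cover the resulting circulant graphs by pieces resembling hypercubes. They then apply the Gaussian bound and a comparison of weak and strong moments. Latała \cite{La} later obtained an upper estimate for arbitrary $A$, with a loss of order $\log\log\log n$ in general and with no loss for $0$-$1$ matrices. His argument combines Gaussian comparison with a delicate decomposition of the vectors $s,t$. Meller \cite{Me} treated more general entries, losing a power of $\log\log n$.

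We first show that the upper estimate holds for all matrices without any loss.

\begin{theorem}
\label{thm:upper}
For every real $n\times n$ matrix $A$ and every integer $p\geq 1$,
\begin{equation}
\label{eq:moment}
\big(\Ex\|X\|^{2p}\big)^{1/(2p)}\leq (4n)^{1/(2p)}\big(8\sigma(A)+20\|A\|_{\ve,2p}\big).
\end{equation}
In particular, $\Ex\|X\|\lesssim \sigma(A)+\|A\|_{\ve,\log(n+1)}$.
\end{theorem}

For circulant matrices this bound can be reversed, which gives our main result.

\begin{theorem}
\label{thm:circ}
Let $a_{ij}=b_{i-j \bmod n}$, where $b_0,\ldots,b_{n-1}$ are real numbers. Then
\[
\Ex\|(a_{ij}\ve_{ij})_{i,j\leq n}\|\sim
\Big(\sum_{j=0}^{n-1}b_j^2\Big)^{1/2}
+\sup_{\|s\|_2,\|t\|_2\leq 1}\Big\|\sum_{i,j=1}^n a_{ij}\ve_{ij}s_it_j\Big\|_{\log(n+1)}.
\]
\end{theorem}

Since $\log\log(n+3)\geq\log\log 4>0$, Theorem \ref{thm:circ} contains both \eqref{eq:LS} and its refinement for $0$-$1$ matrices. The proof uses only the Khintchine and Paley--Zygmund inequalities and the volumetric bound for nets. It needs no earlier estimate for random matrices, no concentration inequality and no splitting of $A$.

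The idea is as follows. A closed walk that contributes to the $2p$-th moment of a symmetric Rademacher matrix visits at most $p+1$ vertices, and it crosses each edge of its spanning tree at least twice. We enlarge the coefficients on this tree. The norm changes by at most $8\sigma(A)$, while the weight of the walk grows enough to pay for the sum over all trees. We are left with submatrices of size at most $p+1$, for which a union bound over a net costs only a constant factor in $L_{2p}$.

\medskip

\noindent
{\bf Remark.} The closest earlier argument is that of Bandeira and van Handel \cite[Section 2]{BvH}. From it we take the use of the edges through which a walk first enters its vertices, and the plan of comparing trace moments with those of a smaller matrix. In \cite{BvH} the remaining factors are bounded by $\max_{i,j}|a_{ij}|$, so the smaller matrix is a Wigner matrix. The new step here is the enlargement along the tree, which allows us to keep those factors. Spanning trees also appear in \cite{La}, where they serve to count connected sets. In the lower estimate, the truncation and the use of the Paley--Zygmund inequality come from \cite{LS}. We shorten that argument by working directly with the translates of a single sum.

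\medskip

\textbf{Organization of the paper.} Section \ref{sec:proofs} contains the complete proofs of Theorems \ref{thm:upper} and \ref{thm:circ}. Section \ref{sec:ext} is not needed for them. There we pass to entries with regularly growing moments and prove the dimension-free upper bounds predicted in \cite[Conjectures 1.2 and 4.3]{LS}.

\section{Proofs of main results}
\label{sec:proofs}

We recall the standard facts about a sum $S=\sum_k x_k\ve_k$ with real coefficients. The Khintchine inequality \cite[Section 4.1]{LT} and its hypercontractive form \cite{Bo} give
\begin{equation}
\label{eq:Kh}
\|S\|_2\lesssim\|S\|_{1/2}
\qquad\mbox{and}\qquad
\|S\|_q\leq\sqrt{\frac{q-1}{r-1}}\,\|S\|_r\quad\mbox{for } q\geq r\geq 2.
\end{equation}
Hence $\|S\|_{4r}\lesssim\|S\|_r$ for all $r\geq 1/2$, and so
\begin{equation}
\label{eq:doubling}
\|A\|_{\ve,4r}\lesssim\|A\|_{\ve,r}\quad\mbox{for } r\geq 1/2.
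\end{equation}
Moreover, $\|S\|_{2q}\leq\sqrt3\|S\|_q$ for $q\geq 2$. Thus the Paley--Zygmund inequality for $|S|^q$ yields
\begin{equation}
\label{eq:PZ}
\Prob\Big(|S|\geq\frac12\|S\|_q\Big)\geq (1-2^{-q})^2\,3^{-q}\geq\frac12\,3^{-q}\quad\mbox{for } q\geq 2.
\end{equation}

\subsection{Proof of Theorem \ref{thm:upper}}

Let $(c_{ij})_{i,j\leq N}$ be a symmetric matrix with zero diagonal. By a \emph{tree} we mean a rooted tree whose vertex set is a subset of $[N]=\{1,\ldots,N\}$. We write $(i,j)\in T$ if $j$ is a child of $i$ in $T$, and we denote by $d_T(i)$ the number of children of $i$. The weight of $T$ is
\[
w(T):=\prod_{(i,j)\in T}d_T(i)\,c_{ij}^2 ,
\]
so a tree with one vertex has weight $1$.

\begin{lemma}
\label{lem:trees}
$(i)$ Let $B$ be a symmetric matrix which vanishes outside the edges of a tree $T$ and satisfies $|B_{ij}|\leq d_T(i)^{-1/2}$ for $(i,j)\in T$. Then $\|B\|\leq 2$.\\
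$(ii)$ If $\sum_j c_{ij}^2\leq 1/16$ for all $i$, then the trees with a given root have total weight at most $2$.
\end{lemma}

\begin{proof}
$(i)$ Write $B=F+F^*$, where $F$ keeps the entries $B_{ij}$ with $(i,j)\in T$. The rows of $F$ have length at most $1$. Their supports are disjoint, because no vertex has two parents. Hence $\|F\|\leq 1$.

$(ii)$ Let $w_h(v)$ be the total weight of the trees with root $v$ and height at most $h$. We show by induction on $h$ that $w_h(v)\leq 2$ for all $v$. Clearly $w_0(v)=1$. A tree is determined by its root $v$, the set $J$ of children of $v$, and the subtrees rooted at the points of $J$. Dropping the requirement that these subtrees be disjoint and avoid $v$, we get
\[
w_{h+1}(v)\leq\sum_{J\subset[N]}\prod_{j\in J}\big(|J|\,c_{vj}^2\,w_h(j)\big)
\leq 1+\sum_{d\geq 1}\frac{d^d}{d!}\Big(2\sum_j c_{vj}^2\Big)^d
\leq\sum_{d\geq 0}\Big(\frac e8\Big)^d\leq 2. \qedhere
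\]
\end{proof}

The next proposition reduces the problem to small submatrices. For $V\subset[N]$ we write $Y_V:=(Y_{ij})_{i,j\in V}$.

\begin{proposition}
\label{prop:local}
Let $Y=(c_{ij}\eta_{ij})_{i,j\leq N}$, where $\eta_{ij}=\eta_{ji}$ and $(\eta_{ij})_{i\leq j}$ are independent uniform signs. Put $\sigma:=\max_i(\sum_j c_{ij}^2)^{1/2}$. Then for every integer $p\geq 1$,
\[
\Ex\|Y\|^{2p}\leq 2N\max_{|V|\leq p+1}\Ex\big(\|Y_V\|+8\sigma\big)^{2p}.
\]
\end{proposition}

\begin{proof}
By the symmetry of the signs and by homogeneity we may assume that $c_{ij}\geq 0$ and $\sigma=1/4$. Let $\Gamma_v$ be the set of walks $\bfu=(u_0,\ldots,u_{2p})$ in the complete graph on $[N]$ which start and end at $v$ and cross every undirected edge an even number of times. Expanding the matrix power gives
\begin{equation}
\label{eq:walks}
\Ex(Y^{2p})_{vv}=\sum_{\bfu\in\Gamma_v}c(\bfu),\qquad\mbox{where } c(\bfu):=\prod_{k=1}^{2p}c_{u_{k-1}u_k}.
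\end{equation}
To $\bfu\in\Gamma_v$ we attach a tree $T(\bfu)$ on the set of vertices visited by $\bfu$. Its root is $v$, and the parent of $j\neq v$ is the vertex from which $\bfu$ first enters $j$. Every edge of $T(\bfu)$ is crossed at least twice, so $T(\bfu)$ has at most $p+1$ vertices.

Fix a tree $T$ with root $v$ and vertex set $V$, where $|V|\leq p+1$. Put
\[
\tilde c_{ij}=\tilde c_{ji}:=c_{ij}+d_T(i)^{-1/2}\quad\mbox{for }(i,j)\in T,
\]
and $\tilde c_{ij}:=c_{ij}$ for all other $i,j\in V$. By Lemma \ref{lem:trees}$(i)$, the matrix $\tilde Y:=(\tilde c_{ij}\eta_{ij})_{i,j\in V}$ satisfies $\|\tilde Y\|\leq\|Y_V\|+2$. For $(i,j)\in T$ and $m\geq 2$ we have
\begin{equation}
\label{eq:gain}
c_{ij}^m\leq c_{ij}^2\,\tilde c_{ij}^{\,m-2}\leq d_T(i)\,c_{ij}^2\,\tilde c_{ij}^{\,m}.
\end{equation}
Therefore $c(\bfu)\leq w(T)\tilde c(\bfu)$ whenever $T(\bfu)=T$. Such walks stay in $V$, and all terms in the expansion \eqref{eq:walks} for $\tilde Y$ are nonnegative. It follows that
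\[
\sum_{\bfu\in\Gamma_v\colon T(\bfu)=T}c(\bfu)\leq w(T)\,\Ex(\tilde Y^{2p})_{vv}
\leq w(T)\,\Ex\big(\|Y_V\|+2\big)^{2p}.
\]
We sum over $T$, using Lemma \ref{lem:trees}$(ii)$, and then over $v$. Since $\|Y\|^{2p}\leq\sum_v(Y^{2p})_{vv}$ and $8\sigma=2$, this proves the assertion.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:upper}]
We apply Proposition \ref{prop:local} to
\[
Y=\begin{pmatrix}0&X\\X^*&0\end{pmatrix},
\]
for which $N=2n$, $\sigma=\sigma(A)$ and $\|Y\|=\|X\|$. If $|V|\leq p+1$ and $Y_V\neq 0$, then $\|Y_V\|=\|(X_{ij})_{i\in I,j\in J}\|$ for nonempty sets $I,J$ determined by $V$, with $|I|+|J|\leq p+1$. The unit spheres of $\er^I$ and $\er^J$ have $1/2$-nets $\mathcal N_I$ and $\mathcal N_J$ with at most $5^{|I|}$ and $5^{|J|}$ points \cite[Corollary 4.2.13]{Ve}. Replacing a sphere by its net costs a factor $2$, so
\[
\|Y_V\|\leq 4\max_{s\in\mathcal N_I,\,t\in\mathcal N_J}\Big|\sum_{i\in I,j\in J}X_{ij}s_it_j\Big|.
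\]
Bounding the maximum of the $2p$-th powers by their sum, we obtain
\[
\big(\Ex\|Y_V\|^{2p}\big)^{1/(2p)}\leq 4\cdot 5^{(p+1)/(2p)}\|A\|_{\ve,2p}\leq 20\|A\|_{\ve,2p}.
\]
Now \eqref{eq:moment} follows from the triangle inequality in $L_{2p}$.

For the last assertion take $p=\lceil\log(n+1)\rceil$. Then $(4n)^{1/(2p)}\leq 2\sqrt e$ and $2p\leq 4\log(n+1)$, so it remains to use \eqref{eq:doubling}.
\end{proof}

\subsection{Proof of Theorem \ref{thm:circ}}

Every row and column of $A$ has length $\|b\|_2$, so the upper estimate is a special case of Theorem \ref{thm:upper}. The rows of $X$ have the same length, hence $\|X\|\geq\|b\|_2$. Put $q:=\max\{2,\frac12\log(n+1)\}$. In view of \eqref{eq:doubling}, it remains to prove that $\|A\|_{\ve,q}\lesssim\Ex\|X\|$.

We regard the indices as elements of $\zet_n$. Fix $s,t$ with $\|s\|_2,\|t\|_2\leq 1$ and let $I:=\{i\colon s_i^2>1/q\}$, so that $|I|\leq q$. By \eqref{eq:Kh},
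\begin{equation}
\label{eq:small}
\Big\|\sum_{i\notin I}\sum_jX_{ij}s_it_j\Big\|_q
\leq\Big(q\sum_{i\notin I}\sum_j a_{ij}^2s_i^2t_j^2\Big)^{1/2}\leq\|b\|_2\leq\Ex\|X\|.
\end{equation}
If $I$ is empty, nothing more is needed. Otherwise consider the sums
\[
S_k:=\sum_{i\in I}\sum_jX_{i+k,j+k}\,s_it_j,\qquad k\in\zet_n .
\]
They satisfy $|S_k|\leq\|X\|$, and they all have the same law because $A$ is circulant.

Let $K\subset\zet_n$ be a maximal set for which the translates $I+k$, $k\in K$, are pairwise disjoint. Maximality gives $K+I-I=\zet_n$. Thus $|K|\geq n/q^2\gtrsim 3^q$, where the last bound holds since $\frac12\log 3<1$. The sums $S_k$, $k\in K$, involve disjoint sets of rows of $X$, so they are independent. By \eqref{eq:PZ},
\[
\Prob\Big(\|X\|\geq\frac12\|S_0\|_q\Big)\geq\Prob\Big(\max_{k\in K}|S_k|\geq\frac12\|S_0\|_q\Big)
\geq 1-\exp\Big(-\frac12\,3^{-q}|K|\Big)\gtrsim 1.
\]
Hence $\|S_0\|_q\lesssim\Ex\|X\|$. We add \eqref{eq:small} and take the supremum over $s$ and $t$. \qed

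\section{Extensions}
\label{sec:ext}

From now on $X=(X_{ij})_{i,j\leq n}$ has independent centered entries such that, for some $\alpha\geq 1$,
\begin{equation}
\label{eq:reg}
\|X_{ij}\|_{2r}\leq\alpha\|X_{ij}\|_r<\infty\quad\mbox{for all } i,j \mbox{ and } r\geq 1.
\end{equation}
Rademacher matrices satisfy this with $\alpha=1$. Let $\sigma$ be the largest Euclidean length of a row or a column of the matrix $(\|X_{ij}\|_2)$. We exclude the trivial case $\sigma=0$ and define
\[
R_I(r):=\sup_{\|s\|_2,\|t\|_2\leq 1}\Big\|\sum_{i,j\notin I}X_{ij}s_it_j\Big\|_r,
\qquad
\gamma:=\max_{1\leq k\leq n}\ \min_{I\subset[n],|I|\leq k}R_I(\log(k+1)).
\]

\begin{theorem}
\label{thm:dimfree}
Under assumption \eqref{eq:reg} we have $\Ex\|X\|\lesssim\alpha(\sigma+\gamma)$.
\end{theorem}

The reverse bound $\sigma+\gamma\leq C(\alpha)\Ex\|X\|$ is \cite[Theorem 4.1]{LS}. Together, the two bounds confirm \cite[Conjectures 1.2 and 4.3]{LS}. We begin with the counterpart of \eqref{eq:moment}.

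\begin{lemma}
\label{lem:general}
For every integer $p\geq 1$,
\[
\big(\Ex\|X\|^{2p}\big)^{1/(2p)}\lesssim n^{1/(2p)}\big(\sigma+\alpha R_\emptyset(2p)\big).
\]
\end{lemma}

\begin{proof}
Multiplying the entries by independent signs changes each side by at most a factor $2$ \cite[Lemma 6.3]{LT}. So we may assume that the entries are symmetrically distributed, and also that $\sigma=1/4$. Define $Y$ as in the proof of Theorem \ref{thm:upper}. Represent its entries as $Y_{ij}=\eta_{ij}|Y_{ij}|$ with signs independent of the absolute values, and define $w(T)$ using $c_{ij}:=\|Y_{ij}\|_2$. Given a tree $T$ on $V$, put
\[
\tilde Y_{ij}=\tilde Y_{ji}:=\eta_{ij}\big(\alpha|Y_{ij}|+d_T(i)^{-1/2}\big)\quad\mbox{for }(i,j)\in T,
\]
and $\tilde Y_{ij}:=\alpha Y_{ij}$ for all other $i,j\in V$. Then $\|\tilde Y\|\leq\alpha\|Y_V\|+2$.

For even $m\geq 2$, condition \eqref{eq:reg} gives $\|Y_{ij}\|_{m+2}\leq\alpha\|Y_{ij}\|_m$, and by induction $\|Y_{ij}\|_m^2\leq\alpha^{m-2}c_{ij}^2$. In place of \eqref{eq:gain} we therefore have
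\[
\Ex Y_{ij}^m\leq c_{ij}^2\big(\alpha\|Y_{ij}\|_m\big)^{m-2}\leq d_T(i)\,c_{ij}^2\,\Ex\tilde Y_{ij}^m\quad\mbox{for }(i,j)\in T,
\]
while $\Ex Y_{ij}^m\leq\Ex\tilde Y_{ij}^m$ on the other edges. Expansion \eqref{eq:walks} now holds with the nonnegative terms $c(\bfu):=\Ex\prod_kY_{u_{k-1}u_k}$, and likewise for $\tilde Y$. By independence, we again have $c(\bfu)\leq w(T)\tilde c(\bfu)$ if $T(\bfu)=T$. Summing as in Proposition \ref{prop:local}, we get
\[
\Ex\|X\|^{2p}\leq 4n\max_{|V|\leq p+1}\Ex\big(\alpha\|Y_V\|+8\sigma\big)^{2p}.
\]
The same nets as before give $(\Ex\|Y_V\|^{2p})^{1/(2p)}\leq 20R_\emptyset(2p)$.
\end{proof}

To remove the dimension we use blocks of doubly exponential size. This method is due to \cite{HLY}, and its application to the present problem is sketched in \cite[Remark 4.5]{LS}. In the version below, a variance computation suffices for the blocks far from the diagonal.

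\begin{proof}[Proof of Theorem \ref{thm:dimfree}]
For $k\geq 1$ let $N_k:=2^{4^k}$ and $p_k:=4^{k-1}$. Since $2p_k\leq\log N_k$, there are sets $I_k\subset[n]$ with $|I_k|\leq N_k$ and $R_{I_k}(2p_k)\leq\gamma$. We take $I_k=[n]$ if $N_k\geq n$. Define $V_0:=\emptyset$, $V_1:=I_1$ and, for $k\geq1$,
\[
V_{k+1}:=V_k\cup I_{k+1}\cup\Big\{j\colon\ \sum_{i\in V_k}\Ex(X_{ij}^2+X_{ji}^2)>\sigma^2N_k^{-2}\Big\}.
\]
The last set has at most $2|V_k|N_k^2$ elements. As $N_{k+1}=N_k^4$ and $N_k\geq 16$, induction gives $|V_k|\leq 2N_k$. The sets $L_k:=V_k\setminus V_{k-1}$, $k\geq 1$, form a partition of $[n]$. Write $X=U+W+W'$, where the three matrices keep the blocks $L_k\times L_l$ with $|k-l|\leq 1$, with $l\geq k+2$, and with $k\geq l+2$, respectively.

For $k\geq 0$ let $Z_k$ be the norm of the principal submatrix of $X$ indexed by $L_{k+1}\cup L_{k+2}$. Treating the three block diagonals of $U$ separately, we see that $\|U\|\leq 3\max_{k\geq 0}Z_k$. Comparison with the Hilbert--Schmidt norm gives $\Ex Z_0\leq\sqrt{2N_2}\,\sigma$. For $k\geq 1$ the set $L_{k+1}\cup L_{k+2}$ is disjoint from $I_k$ and has at most $2N_{k+2}=2^{64p_k+1}$ elements. Hence Lemma \ref{lem:general} yields $\|Z_k\|_{2p_k}\leq M:=C(\sigma+\alpha\gamma)$, and
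\[
\Ex\max_{k\geq 1}Z_k\leq 2M\Big(1+\sum_{k\geq 1}\Ex\Big(\frac{Z_k}{2M}\Big)^{2p_k}\Big)\leq 4M.
\]
Thus $\Ex\|U\|\lesssim\sigma+\alpha\gamma$.

Let $W_j$ be the $j$-th column of $W$ and put $m_j:=\Ex\|W_j\|_2^2$. We have $W_j=0$ for $j\in V_2$. If $j\in L_{k+2}$ with $k\geq 1$, then $W_j$ is supported on $V_k$ and $j\notin V_{k+1}$. Therefore $m_j\leq\sigma^2N_k^{-2}$, and also $\sum_{j\in L_{k+2}}m_j\leq 2N_k\sigma^2$. By \eqref{eq:reg} and the triangle inequality in $L_2$, $\Ex\|W_j\|_2^4\leq\alpha^4m_j^2$. The terms of the sum $WW^*=\sum_jW_jW_j^*$ are independent, so
\[
\Ex\|WW^*-\Ex WW^*\|_{\mathrm{HS}}^2\leq\sum_j\Ex\|W_j\|_2^4
\leq\alpha^4\sigma^4\sum_{k\geq 1}\frac{2}{N_k}\leq\alpha^4\sigma^4 .
\]
The matrix $\Ex WW^*$ is diagonal with entries at most $\sigma^2$. Hence $\Ex\|W\|^2\leq(1+\alpha^2)\sigma^2$. The same argument applies to the transpose of $W'$, which completes the proof.
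\end{proof}

\begin{thebibliography}{99}

\bibitem{BvH} A.~S.~Bandeira and R.~van Handel,
\textit{Sharp nonasymptotic bounds on the norm of random matrices with independent entries},
Ann. Probab. \textbf{44} (2016), 2479--2506.

\bibitem{Bo} A.~Bonami,
\textit{\'Etude des coefficients de Fourier des fonctions de $L^p(G)$},
Ann. Inst. Fourier (Grenoble) \textbf{20} (1970), no.~2, 335--402.

\bibitem{La} R.~Latała,
\textit{On the spectral norm of Rademacher matrices}, arXiv:2405.13656.

\bibitem{LS} R.~Latała and W.~Świątkowski,
\textit{Norms of randomized circulant matrices}, arXiv:2106.03139.

\bibitem{HLY} R.~Latała, R.~van Handel and P.~Youssef,
\textit{The dimension-free structure of nonhomogeneous random matrices},
Invent. Math. \textbf{214} (2018), 1031--1080.

\bibitem{LT} M.~Ledoux and M.~Talagrand,
\textit{Probability in Banach Spaces}, Springer-Verlag, Berlin, 1991.

\bibitem{Me} R.~Meller,
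\textit{Spectral norm of matrices with independent entries up to polyloglog}, arXiv:2512.23673.

\bibitem{Ve} R.~Vershynin,
\textit{High-Dimensional Probability}, Cambridge University Press, Cambridge, 2018.

\end{thebibliography}
\end{document}
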